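\documentclass[12pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb R}
\newcommand{\Hk}{\mathcal H_k}
\newcommand{\WF}{\operatorname{WF}}

\title{Spherical summation and orthogonal series:\\ Luzin's problem for the Laplacian}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We construct a smooth convex domain in $\R^3$, arbitrarily close to the ball, and a continuous function whose expansion in Dirichlet eigenfunctions diverges almost everywhere on an open set that fills nearly all the domain. The function is zero on that set, and the Rademacher--Menshov bounds are optimal there. The same happens for some smooth metric on every closed manifold of dimension $n\ge2$.
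\end{abstract}

\section{Introduction}

A classical question about the disc multiplier, still unanswered, is Luzin's problem in several variables: do the spherical sums
\[
S_\lambda f(x)=\int_{4\pi^2|\xi|^2\le\lambda}\widehat f(\xi)\,e^{2\pi i x\cdot\xi}\,d\xi
\]
converge almost everywhere for every $f\in L^2(\R^n)$? These operators are the spectral projections of $-\Delta$, and the question has long been studied in that generality (see \cite{AIN}). Let $L$ be the Dirichlet Laplacian of a smooth bounded domain, or the Laplacian of a closed Riemannian manifold, with eigenvalues $\lambda_j\geq 0$ and orthonormal eigenfunctions $\phi_j$. Then
\[
S_\lambda f=\sum_{\lambda_j\le\lambda}\langle f,\phi_j\rangle\,\phi_j .
\]

In one dimension the answer is Carleson's theorem \cite{Car}. In higher dimensions most of the neighbouring questions are understood. C.~Fefferman \cite{Fef} proved that convergence in $L^p$ fails for every $p\ne2$, and closed manifolds inherit this failure \cite{KST}. For $p<2$ almost everywhere convergence fails too \cite{MN}. C\'ordoba \cite{Cor1,Cor2} and Mockenhaupt \cite{Moc} recovered boundedness in $L^p_{\rm rad}L^2_{\rm ang}(\R^n)$ for $2n/(n+1)<p<2n/(n-1)$. As for means of positive order, a proof of the local smoothing conjecture, which implies the Bochner--Riesz conjecture, has recently been announced \cite{OAI}.

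For $p=2$ and a general Laplacian, the known results are those valid for every orthonormal system. The Rademacher--Menshov theorem and Weyl's law give (see \cite{Mea1})
\begin{equation}\label{RM}
\begin{aligned}
\sum|\langle f,\phi_j\rangle|^2\log^2(2+\lambda_j)<\infty\ &\Longrightarrow\ S_\lambda f\to f\ \text{ a.e.},\\
f\in L^2\ &\Longrightarrow\ S_\lambda f=o(\log\lambda)\ \text{ a.e.}
\end{aligned}
\end{equation}
In the model spaces there is also a localisation principle: if $f\in L^2$, then $S_\lambda f\to0$ almost everywhere off the support of $f$. This holds in $\R^n$ \cite{CS}, on the torus \cite{Ash} and on the round sphere \cite{Mea2}.

Menshov \cite{Men} and Tandori showed that \eqref{RM} is sharp for orthonormal systems built for the purpose (see \cite{KS}). Here we prove that the eigenfunctions of a Laplacian can be just as bad. Let us say that $L$ \emph{diverges maximally} on an open set $\Omega$ when the following is true. For all nondecreasing $\Phi,\Psi:\R\to[1,\infty)$ with $\Phi(\lambda)\Psi(\lambda)^{1/2}=o(\log\lambda)$, there is a continuous function $f$, \emph{identically zero on $\Omega$}, such that
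\[
\sum\Psi(\lambda_j)|\langle f,\phi_j\rangle|^2<\infty,\qquad
\limsup_{\lambda\to\infty}\frac{|S_\lambda f(x)|}{\Phi(\lambda)}=\infty\quad\text{for a.e. }x\in\Omega .
\]
For such an operator Carleson's theorem fails, the localisation principle fails, and neither line of \eqref{RM} can be improved. Our main result (Theorem~\ref{domain}) is this:

\begin{quote}\emph{There are $C^\infty$ strictly convex domains in $\R^3$, arbitrarily close to the unit ball, whose Dirichlet Laplacian diverges maximally outside a set of arbitrarily small volume.}
\end{quote}

In Section~4 we obtain the same conclusion for small perturbations of the round metric of $S^2$, and for a suitable metric on any closed manifold of dimension $n\ge2$. We also give a closed manifold on which the divergence set has full measure. We know of no earlier example, for a smooth domain or metric, of an $L^2$ eigenfunction expansion that diverges on a set of positive measure.

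We do not settle the problem in $\R^n$, on the torus, or for plane domains. The examples do show that a positive answer in $\R^n$ cannot rest on the local form of the operator alone.

\medskip

The mixed norm estimates of \cite{Cor2} exploit the fact that the disc multiplier treats all spherical harmonics of a given degree alike. A slight loss of symmetry splits each of these blocks, and thereby puts its elements in some order. We choose the splitting so that it imitates Menshov's example.

That a multiple eigenvalue of $S^2$ can be split in any prescribed way goes back to Colin de Verdi\`ere \cite{CdV}, and the role of great circles in the splitting goes back to Weinstein \cite{Wei}. The difficulty is that we must do it infinitely often, and the first perturbation is far stronger than all the later ones. We therefore use harmonics concentrated on two transversal pencils of great circles with a common focus. As in holography, they can be coupled by a perturbation supported in an arbitrarily small disc around the focus. The pencils of the later steps have other foci and avoid that disc.

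(We write $A\lesssim B$ for $A\le CB$, with $C$ independent of the large parameter $k$.)

\section{Spherical harmonics along a pencil of great circles}

Let $\mathcal H_l$ be the space of real spherical harmonics of degree $l$ on $S^2$, and $\Pi_l$ the orthogonal projection onto it. We shall deal with families of smooth functions depending on a large integer $k$. A family is \emph{negligible} on a set if it and each of its derivatives are $O(k^{-n})$ there for every $n$; when no set is named we mean $S^2$. It is \emph{moderate} if, up to a negligible family, it consists of polynomials of degree $O(k)$ bounded by a fixed power of $k$. When there are further indices, all statements are uniform in them. The wave front set $\WF(u)\subset TS^2$ of a moderate family, and its standard properties (W1)--(W4), are recalled in the Appendix.

Fix $0<\delta<1/100$, and let $U$ be the open disc of radius $\delta$ centred at $(0,0,1)$. Given $p$ on the equator $x_3=0$, we use polar coordinates $(\vartheta,\varphi)$ with pole $p$, chosen so that $x_3=\sin\vartheta\sin\varphi$. The \emph{slope} of a point $x\ne\pm p$, and of the great circle through $p$ and $x$, is $s_p(x)=|\sin\varphi|$.

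Let us consider an open disc $B$ and a compact set $K$ such that $\pm p\notin\overline B\cup K$ and
\begin{equation}\label{geo}
s_p\le\delta\ \text{ on }K,\qquad |s_p-s|\le\delta\ \text{ on }\overline B,
\end{equation}
for some $s\in(0,1)$ whose distance to $\{0,\frac12,1\}$ is at least $10\delta$.

\begin{proposition}\label{sphere}
Assume \eqref{geo}, let $D$ be a disc centred at $p$, and put $N=[k^{1/20}]$. There are real moderate families $g$, $V$ and $e_\mu\in\Hk$ $(\mu\in\mathbb Z$, $|\mu|\le N)$ with the following properties.
\begin{enumerate}
\item[i)] $V$ is supported in $D$, $g$ is supported in $U$, $|g|\le1$, $\|g\|_{C^2}\lesssim k^2$, and $\Pi_kg=\sum_\mu e_\mu$.
\item[ii)] $\Pi_k(Ve_\mu)-\mu e_\mu$ is negligible.
\item[iii)] $e_\mu$, $\Pi_lg$ and $\Pi_l(Ve_\mu)$ are negligible on $K$, uniformly in $l$. The components of $g$ and $Ve_\mu$ of degree greater than $4k$ are negligible.
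\item[iv)] For large $k$, on at least nine tenths of $B$,
\[
\max_{1\le J\le N}\Big|\sum_{\mu=1}^Je_\mu\Big|\ge c\log k,
\]
where $c>0$ depends only on $\delta$.
\end{enumerate}
\end{proposition}

Given a closed arc $I$ of values of $\varphi$, of length less than $\pi$, the \emph{pencil} $Z_I$ is the union of the corresponding great circles through $p$. A family is \emph{carried} by $Z_I$ if it is negligible on every compact set disjoint from $Z_I$.

\begin{lemma}\label{flow}
Let $u$ be moderate.

\emph{a)} Suppose that the vectors of $\WF(u)$ are nonzero, and that the great circles tangent to them miss a compact set $X$. Then $\Pi_lu$ is negligible on $X$, uniformly in $l$.

\emph{b)} If $u\in\Hk$ is carried by $Z_I$, then $\WF(u)$ consists of unit vectors tangent to circles of the pencil.
\end{lemma}

\begin{proof}
The operator $\Lambda=(-\Delta+\frac14)^{1/2}$ equals $l+\frac12$ on $\mathcal H_l$, so
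\[
\Pi_lu=\frac1{2\pi}\int_0^{2\pi}e^{-it(l+1/2)}e^{it\Lambda}u\,dt .
\]
Part a) follows from (W4) and (W1).

In b), $\WF(u)$ consists of unit vectors by (W3). It is invariant under the geodesic flow by (W4), and it lies over $Z_I$ by (W1). Hence its vectors are tangent to great circles contained in $Z_I$. Such a circle must meet a great circle through $p$ that is not in the pencil, and it can only do so at $\pm p$. So it belongs to the pencil.
\end{proof}

Fix $\psi\in C_c^\infty(0,1)$ with $\psi\ge0$, $\int\psi^2=1$ and $\psi\ge\frac12$ on $[0.01,0.99]$. The \emph{bumps} of an arc $I_0=[\alpha_0,\alpha_0+\ell]$ are the orthonormal functions
\[
\psi_i(\alpha)=(N/\ell)^{1/2}\,\psi\big(N(\alpha-\alpha_0)/\ell-i+1\big),\qquad 1\le i\le N .
\]
We also write
\[
\Theta(\vartheta)=(\pi\sin\vartheta)^{-1/2}\cos\big((k+\tfrac12)\vartheta-\tfrac\pi4\big).
\]

\begin{lemma}\label{beams}
Let $\psi_i$ be the bumps of an arc $I_0\subset I$. There are orthonormal $b_1,\dots,b_N\in\Hk$, carried by $Z_I$, such that
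\[
b_i(\vartheta,\varphi)=\psi_i(\varphi)\Theta(\vartheta)+O(N^{-4})
\]
for $\varphi\in I$ and $\vartheta$ in any fixed compact subset of $(0,\pi)$.
\end{lemma}

\begin{proof}
Let us consider the harmonics of degree $k$
\[
Q_\alpha=\big(\cos\vartheta+i\sin\vartheta\cos(\varphi-\alpha)\big)^k,\qquad
E_j=\frac{\sqrt k}{\sqrt2\,\pi}\int\psi_j(\alpha)\operatorname{Re}Q_\alpha\,d\alpha .
\]
Since $|Q_\alpha|^2=(1-\sin^2\vartheta\sin^2(\varphi-\alpha))^k$, the functions $E_j$ are carried by $Z_I$. For $\alpha,\varphi\in I$ and $\vartheta$ in a compact subset of $(0,\pi)$, the same formula gives $|Q_\alpha|\le e^{-ck(\varphi-\alpha)^2}$. Laplace's method yields
\[
\int_{|\alpha-\varphi|\le\pi/2}Q_\alpha\,d\alpha=\Big(\frac{2\pi}{k\sin\vartheta}\Big)^{1/2}e^{i((k+1/2)\vartheta-\pi/4)}+O(k^{-3/2}).
\]
As $\|\psi_j\|_{C^1}\lesssim N^{3/2}$ and $k^{1/2}\ge N^{10}$, we obtain $E_j=\psi_j(\varphi)\Theta(\vartheta)+O(N^{-8})$.

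For complex null vectors $\zeta,\zeta'$, the integral of $(\zeta\cdot x)^k(\zeta'\cdot x)^k$ over $S^2$ is a constant multiple of $(\zeta\cdot\zeta')^k$. Therefore
\[
\langle\operatorname{Re}Q_\alpha,\operatorname{Re}Q_{\alpha'}\rangle
=\frac{d_k}2\Big(\cos^{2k}\frac{\alpha-\alpha'}2+\sin^{2k}\frac{\alpha-\alpha'}2\Big),
\]
where $d_k=\|Q_\alpha\|_2^2=2\pi(\pi/k)^{1/2}(1+O(1/k))$. The sine term is exponentially small for $\alpha,\alpha'\in I$. On $[-\pi,\pi]$, the kernel $\frac{kd_k}{4\pi^2}\cos^{2k}(t/2)$ has integral $1+O(1/k)$ and first absolute moment $O(k^{-1/2})$. Hence $\langle E_i,E_j\rangle=\delta_{ij}+O(N^{-7})$.

The Gram matrix $G$ thus satisfies $\|G-\mathrm{Id}\|\lesssim N^{-6}$, and we may take $b_i=\sum_j(G^{-1/2})_{ij}E_j$.
\end{proof}

The next lemma is the heart of the construction.

\begin{lemma}\label{holo}
Suppose that $Z_I\cap Z_{I'}=\{\pm p\}$. For $1\le j\le N$, let $v_j$ and $u_j$ be unit vectors of $\Hk$ carried by $Z_I$ and $Z_{I'}$ respectively. Put
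\[
Ae=\sum_{j=1}^Nj\big(\langle e,u_j\rangle v_j+\langle e,v_j\rangle u_j\big).
\]
Then the products $\langle u_i,v_j\rangle$ are negligible. Moreover, there is a real moderate family $V$ supported in $D$ such that $\Pi_k(Ve)-Ae$ is negligible for every moderate $e\in\Hk$. Its wave front set consists of vectors $\xi+\eta$ at the point $p$, where $\xi$ and $\eta$ are unit vectors tangent to circles of $Z_I$ and $Z_{I'}$.
\end{lemma}

\begin{proof}
Let $\mathcal P=\bigoplus_{l=0}^k\mathcal H_{2l}$. The map $T:V\mapsto\Pi_kV\Pi_k$ sends $\mathcal P$ into the space of symmetric operators on $\Hk$, and both spaces have dimension $(k+1)(2k+1)$. For the Hilbert--Schmidt product, the adjoint $T^*$ takes an operator to the restriction of its kernel to the diagonal. So $T^*T$ has kernel $\big(\frac{2k+1}{4\pi}P_k(x\cdot y)\big)^2$, where $P_k$ is the Legendre polynomial.

By the Funk--Hecke theorem and the classical formula for $\int_{-1}^1P_k^2P_{2l}$ (see \cite[\S6.8]{AAR}), $T^*T$ acts on $\mathcal H_{2l}$ as multiplication by
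\begin{equation}\label{gamma}
\gamma_l=\frac{(2k+1)^2}{4\pi(2k+2l+1)}\,\frac{a(l)^2\,a(k-l)}{a(k+l)},\qquad
a(t)=\frac{\Gamma(t+\frac12)}{\sqrt\pi\,\Gamma(t+1)} .
\end{equation}
The function $a$ is decreasing and comparable to $(1+t)^{-1/2}$, so $\gamma_l\gtrsim1$. Thus $T$ is bijective, and the solution of $TV_0=A$ is
\[
V_0=\sum_{l=0}^k\gamma_l^{-1}\,\Pi_{2l}(T^*A),\qquad T^*A=2\sum_jj\,u_jv_j .
\]

By Lemma~\ref{flow} b) and (W2), the wave front set of $u_iv_j$ is contained in the set $\Sigma$ of sums $\xi+\eta$ as in the statement, based at $p$ or at $-p$. Since $\xi\ne\pm\eta$, their lengths lie in a compact subset of $(0,2)$. In particular $\Pi_0(u_iv_j)$ is negligible by (W3), which is the first assertion.

Let $h=(k+\frac12)^{-1}$. We have $|(\log a)^{(n)}(t)|\le C_nt^{-n}$ for $t\ge1$ and $n\ge1$. Hence $\gamma_l^{-1}$, regarded through \eqref{gamma} as a function of the real variable $h(2l+\frac12)$, is bounded in $C^\infty$ on compact subsets of $(0,2)$, uniformly in $k$. Multiply it by a cutoff in $C_c^\infty(0,2)$ equal to one near the lengths just mentioned, and call the result $F_h$. By (W3) and the bound $\gamma_l\gtrsim 1$, the difference $V_0-F_h(h\Lambda)T^*A$ is negligible. Using (W3) again, we get $\WF(V_0)\subset\Sigma$. So $V_0$ is negligible away from $\pm p$.

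Finally take $\chi\in C_c^\infty(D)$ equal to one near $p$ and to zero near $-p$, and put $V=2\chi V_0$. For $e,e'\in\Hk$ the function $V_0ee'$ is even, so
\[
\int Vee'=\int\big(\chi(x)+\chi(-x)\big)V_0ee' .
\]
The right side differs from $\int V_0ee'=\langle Ae,e'\rangle$ by a negligible multiple of $\|e\|_2\|e'\|_2$.
\end{proof}

We also need a periodic version of the matrix used by Menshov.

\begin{lemma}\label{menshov}
The $N\times N$ matrix with entries $H_{ij}=\big(N\sin\frac{\pi(i-j+1/2)}N\big)^{-1}$ is orthogonal, and $\sum_{j\le i}H_{ij}\ge\frac1\pi\log i$.
\end{lemma}

\begin{proof}
Evaluate the identity $\sum_{n=0}^{N-1}\cot(t+\pi n/N)=N\cot Nt$, and its derivative, at $t=\pi/2N$. The derivative shows that the rows have length one. The identity itself, together with
\[
\frac1{\sin x\sin y}=\frac{\cot x-\cot y}{\sin(y-x)},
\]
shows that they are orthogonal. The inequality follows from $0<\sin t\le t$ on $(0,\pi)$.
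\end{proof}

\begin{proof}[Proof of Proposition~\ref{sphere}]
Let $I$ be the range of $\varphi$ on $\overline B$, and let $I'=[\frac\pi2-\delta,\frac\pi2+\delta]$, which is its range on $\overline U$. The slopes in $Z_I$ lie in $[9\delta,1-9\delta]$, and those in $Z_{I'}$ are at least $1-\delta$. So the two pencils meet only at $\pm p$, and both miss $K$.

Apply Lemma~\ref{beams} to the bumps $\psi_i$ of $I$, obtaining $b_i$, and put $v_j=\sum_iH_{ij}b_i$. Apply it again to the bumps $\psi'_j$ of $[\frac\pi2-\frac\delta4,\frac\pi2+\frac\delta4]\subset I'$, obtaining $u_j$. Both $\{u_j\}$ and $\{v_j\}$ are orthonormal. Let $A$ and $V$ be as in Lemma~\ref{holo}.

Take $\chi\in C_c^\infty(-\frac\delta3,\frac\delta3)$ with $0\le\chi\le1$ and $\chi=1$ on $[-\frac\delta4,\frac\delta4]$, and define
\begin{gather*}
g=\chi(\vartheta-\tfrac\pi2)\,\chi(\varphi-\tfrac\pi2)\cos\big((k+\tfrac12)\vartheta-\tfrac\pi4\big),\qquad
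w_j^\pm=\frac{u_j\pm v_j}{\sqrt2},\\
e_{\pm j}=\langle g,w_j^\pm\rangle\,w_j^\pm\quad(1\le j\le N),\qquad e_0=\Pi_kg-\sum_{\mu\ne0}e_\mu .
\end{gather*}
Property i) is clear. The $w_j^\pm$ are orthonormal up to negligible errors, and
\[
Ae=\sum_jj\big(\langle e,w_j^+\rangle w_j^+-\langle e,w_j^-\rangle w_j^-\big).
\]
Hence $Ae_\mu-\mu e_\mu$ is negligible for all $\mu$, including $\mu=0$. This gives ii).

\medskip

To prove iii), observe that $\WF(g)$ consists of the unit vectors $\pm\nabla\vartheta$ at points of $U$. By Lemma~\ref{flow} a), every $\Pi_lg$ is carried by $Z_{I'}$. Consequently the $e_\mu$ are negligible on $K$, and $\WF(e_\mu)$ consists of unit vectors tangent to circles of one of the two pencils.

By (W2), $\WF(Ve_\mu)$ consists of vectors $\xi+\eta+\zeta$ at $p$, with $\xi,\eta$ as in Lemma~\ref{holo} and $\zeta$ of either type. The vertical component of such a sum is within $3\delta$ of one of the numbers
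\[
\pm s\pm1\pm s,\qquad \pm s\pm1\pm1 ,
\]
and all of these have absolute value at least $10\delta$. So the sum has vertical component at least $7\delta$ in absolute value, and it has length at most $3$. The great circle tangent to it therefore has slope greater than $\delta$, and misses $K$. Now iii) follows from Lemma~\ref{flow} a) and (W3).

\medskip

It remains to prove iv). The products $\langle g,v_j\rangle$ are negligible because $\overline U$ misses $Z_I$, and the $u_j$ are negligible on $\overline B$. The $\psi'_j$ are translates of one another, so Lemma~\ref{beams} gives
\[
\langle g,u_j\rangle=\beta N^{-1/2}+O(N^{-4}),
\]
where $\beta$ does not depend on $j$. For large $k$ it lies between two positive constants that depend only on $\delta$.

Divide $I$ into $N$ equal subarcs. At a point of $B$ with $\varphi$ in the $i$th subarc we find
\[
\sum_{\mu=1}^ie_\mu=\frac12\sum_{j\le i}\langle g,u_j\rangle v_j+o(1)
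=\frac\beta2\,N^{-1/2}\psi_i(\varphi)\,\Theta(\vartheta)\sum_{j\le i}H_{ij}+o(1).
\]
Suppose that $i\ge\sqrt N$, that $\varphi$ is in the central $98\%$ of its subarc, and that $|\cos((k+\frac12)\vartheta-\frac\pi4)|\ge\frac1{100}$. Then Lemma~\ref{menshov} shows that this quantity is at least $c\log k$ in absolute value. As $k\to\infty$, the three conditions exclude portions of $B$ which tend to $0$, to $2\%$ and to less than $1\%$.
\end{proof}

\section{Divergence in a convex domain}

For a small real function $W\in C^\infty(S^2)$ let us consider the domain
\[
\mathcal D_W=\{rx:\ x\in S^2,\ 0\le r<1-W(x)\}\subset\R^3 .
\]
It is strictly convex when $\|W\|_{C^2}$ is small enough.

\begin{theorem}\label{domain}
Given $\eta>0$ and an integer $n_0\ge2$, there is $W\in C^\infty(S^2)$, supported in a disc of radius $\eta$ and with $\|W\|_{C^{n_0}}<\eta$, such that the Dirichlet Laplacian of $\mathcal D_W$ diverges maximally on an open set $\Omega$ with $|\mathcal D_W\setminus\Omega|<\eta$.
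\end{theorem}

We shall not need to identify the eigenfunctions of $\mathcal D_W$. Approximate ones are enough, by the following observation.

\begin{lemma}\label{spectral}
Let $L$ be a self-adjoint operator on an $L^2$ space, let $\nu\in\R$ and $\tau,\sigma>0$, and put $\nu_J=\nu+(J+\frac12)\tau$. Suppose that
\[
f=\sum_{|\mu|\le N}q_\mu+(L-\nu)q+f',
\]
where $q$ and the $q_\mu$ are in the domain of $L$ and
\[
\|(L-\nu-\mu\tau)q_\mu\|_2\le\sigma\tau,\qquad \tau\|q\|_2\le\sigma,\qquad\|f'\|_2\le\sigma .
\]
Then
\[
\Big\|\max_{1\le J\le N}\Big|(S_{\nu_J}-S_{\nu_0})f-\sum_{\mu=1}^Jq_\mu\Big|\,\Big\|_2\le9N^{3/2}\sigma .
\]
\end{lemma}

\begin{proof}
Let $P=S_{\nu_J}-S_{\nu_0}$. The number $\nu+\mu\tau$ is at distance at least $\tau/2$ from both $\nu_0$ and $\nu_J$. By the spectral theorem, $\|Pq_\mu-q_\mu\|_2\le2\sigma$ if $1\le\mu\le J$, and $\|Pq_\mu\|_2\le2\sigma$ otherwise. Also $\|P(L-\nu)q\|_2\le(N+1)\sigma$. So for each $J$ the error has norm at most $9N\sigma$, and we sum the squares over $J$.
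\end{proof}

Let $j_l$ denote the spherical Bessel functions. They and all their derivatives are bounded by one on $\R$. The Dirichlet eigenfunctions of the unit ball are $j_l(\kappa r)Y(x)$, with $Y\in\mathcal H_l$ and $j_l(\kappa)=0$. We need one eigenvalue that is well separated from the others of comparable degree.

\begin{lemma}\label{bessel}
For large $k$, the function $j_k$ has a zero $\kappa\in[k^4,k^4+4]$, and $|j_l(\kappa)|\gtrsim k^{-7}$ for all $l\le4k$, $l\ne k$.
\end{lemma}

\begin{proof}
We have (see \cite[\S3.4]{Wat})
\[
zj_l(z)=\operatorname{Im}\Big[e^{i(z-l\pi/2)}\sum_{n=0}^l\frac{(l+n)!}{n!\,(l-n)!}\Big(\frac i{2z}\Big)^n\Big],
\]
and $(l+n)!/(l-n)!\le(l(l+1))^n$. Hence, for $z\ge l(l+1)$,
\begin{equation}\label{asym}
zj_l(z)=\sin\big(z-\tfrac{l\pi}2\big)+\frac{l(l+1)}{2z}\cos\big(z-\tfrac{l\pi}2\big)+O(l^4/z^2).
\end{equation}
This gives the zero $\kappa$, and it shows that $|\cos(\kappa-k\pi/2)|\to1$. If $l-k$ is odd, then $|\kappa j_l(\kappa)|\to1$. If $l-k$ is even and nonzero, we compare \eqref{asym} for $l$ and for $k$, and get
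\[
|\kappa j_l(\kappa)|=\frac{|l(l+1)-k(k+1)|}{2\kappa}(1+o(1))+O(k^{-4})\gtrsim k^{-3}.\qedhere
\]
\end{proof}

Put $\rho_l(r)=\kappa j_l(\kappa r)$ and $\rho=\rho_k$. By \eqref{asym},
\begin{equation}\label{rho}
r\rho(r)=\sin(\kappa r-k\pi/2)+o(1)
\end{equation}
uniformly on compact subsets of $(0,\infty)$. Lommel's integral gives $\int_0^1\rho^2r^2dr=\frac12\rho_{k+1}(1)^2\to\frac12$. Fix a nonzero $\chi_0\in C_c^\infty(\frac14,\frac12)$ with $0\le\chi_0\le\frac15$. The projection of $\chi_0\rho$ onto $\rho$ in $L^2((0,1),r^2dr)$ is $b\rho$, where $b\to\int\chi_0>0$.

\begin{proposition}\label{step}
With the hypotheses and notation of Proposition~\ref{sphere}, let $W_0\in C^\infty(S^2)$ be supported in $K$, with $|W_0|\le\frac1{10}$. Define
\[
f_k(rx)=\chi_0(r)\rho(r)g(x).
\]
For every sufficiently large $m$, and all $k$ large enough in terms of $m$, the following holds with $\epsilon=k^{-m}$. If $W$ is smooth and
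\begin{equation}\label{close}
\|W-W_0-\epsilon V\|_{C^2}\le\epsilon^2,
\end{equation}
then there are $\nu_0<\dots<\nu_N\le k^{20}$ such that, in $\mathcal D_W$,
\begin{equation}\label{main}
\Big\|\max_{1\le J\le N}\Big|(S_{\nu_J}-S_{\nu_0})f_k-b\rho\sum_{\mu=1}^Je_\mu\Big|\,\Big\|_2\le\frac1k .
\end{equation}
\end{proposition}

\begin{proof}
The letter $C$ will denote exponents independent of $k$, $m$ and $W$. Once $m$ is fixed, negligible terms are $O(\epsilon^2)$.

For a function $y$ on $\{r\le2\}$ let us define
\[
y^\partial(x)=y\big((1-W(x))x\big),\qquad y^W(rx)=y(rx)-\chi_1(r)\,y^\partial(x),
\]
where $\chi_1$ is smooth, zero on $[0,\frac12]$ and one on $[\frac34,2]$. Then $y^W$ vanishes on $\partial\mathcal D_W$, and $\|y^W-y\|_{C^2}\lesssim\|y^\partial\|_{C^2(S^2)}$.

\medskip

\noindent\textbf{The functions $q_\mu$.} Put $t_\mu=1+\mu\epsilon$ and
\[
y_\mu(rx)=\rho(t_\mu r)\,e_\mu(x)+\epsilon\,\rho'(1)\sum_{l\le4k,\ l\ne k}\frac{\rho_l(t_\mu r)}{\rho_l(1)}\,\Pi_l(Ve_\mu)(x).
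\]
This is an exact solution of $-\Delta y_\mu=t_\mu^2\kappa^2y_\mu$ in $\R^3$. By Lemma~\ref{bessel}, its coefficients are $O(k^C)$.

Let us estimate $y_\mu^\partial$ and its first two derivatives. At points of $K$ they are negligible, by property iii). Outside $K$ we have $W_0=0$, and therefore
\[
t_\mu(1-W)=1+\epsilon(\mu-V)+O(\epsilon^2k^C).
\]
Since $\rho(1)=0$, Taylor's formula and property iii) give there
\begin{align*}
y_\mu^\partial&=\epsilon\rho'(1)\Big[(\mu-V)e_\mu+\sum_{l\ne k}\Pi_l(Ve_\mu)\Big]+O(\epsilon^2k^C)\\
&=\epsilon\rho'(1)\big[\mu e_\mu-\Pi_k(Ve_\mu)\big]+O(\epsilon^2k^C),
\end{align*}
with errors measured in $C^2$. By property ii) we conclude that $\|y_\mu^\partial\|_{C^2}=O(\epsilon^2k^C)$.

Let $L$ be the Dirichlet Laplacian of $\mathcal D_W$, and put $\nu=\kappa^2$, $\tau=2\epsilon\kappa^2$ and $q_\mu=b\,y_\mu^W$. As $t_\mu^2\kappa^2=\nu+\mu\tau+O(\epsilon^2k^C)$, we have obtained
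\begin{equation}\label{qmu}
\|(L-\nu-\mu\tau)q_\mu\|_2=O(\epsilon^2k^C),\qquad\|q_\mu-b\rho\,e_\mu\|_\infty=O(\epsilon k^C).
\end{equation}

\medskip

\noindent\textbf{The function $q$.} Let $L_l=-\partial_r^2-\frac2r\partial_r+l(l+1)r^{-2}$ be the radial part of the Dirichlet Laplacian of the unit ball in degree $l$. Its eigenvalues are the squares of the positive zeros of $j_l$. For $l\le4k$, $l\ne k$, Lemma~\ref{bessel} and the bound $|j_l'|\le1$ show that they are at distance at least $k^{-C}$ from $\nu$. The same is true for the eigenvalues of $L_k$ other than $\nu$, because the zeros of $j_k$ are at least $\pi$ apart.

Since $\chi_0\rho-b\rho$ is orthogonal to $\rho$, we can solve
\[
(L_l-\nu)z_l=\chi_0\rho\quad(l\le4k,\ l\ne k),\qquad(L_k-\nu)z_k=\chi_0\rho-b\rho,
\]
with $z_l(1)=0$ and $\|z_l\|_{L^2(r^2dr)}=O(k^C)$. These equations are oscillatory on $[\frac14,2]$, where $l(l+1)r^{-2}\lesssim\kappa^{1/2}$. So their solutions continue up to $r=2$, with $\|z_l\|_{C^3[1/2,2]}=O(k^C)$.

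Put $y(rx)=\sum_{l\le4k}z_l(r)\,\Pi_lg(x)$. By property iii),
\[
(-\Delta-\nu)y=f_k-b\rho\,\Pi_kg+O(\epsilon^2)\quad\text{in }\{r<2\}.
\]
On $K$ the function $y^\partial$ and its first two derivatives are negligible. Outside $K$ they are $O(\epsilon k^C)$, because $z_l(1)=0$. Let $q=y^W$. Using \eqref{qmu} and $\Pi_kg=\sum e_\mu$, we get
\[
\Big\|f_k-\sum_\mu q_\mu-(L-\nu)q\Big\|_2=O(\epsilon k^C),\qquad\tau\|q\|_2=O(\epsilon k^C).
\]

Thus Lemma~\ref{spectral} applies with $\sigma=\epsilon k^C$. Together with \eqref{qmu}, it gives \eqref{main} as soon as $m$ is large enough.
\end{proof}

The passage to a single function is a category argument in the manner of Banach and Saks. We state it so that it also covers the operators of the next section.

\begin{lemma}\label{baire}
Let $\mathcal X_0$ be a linear space of $C_c^\infty$ functions that vanish on an open set $\Omega$. Let $\mathcal Q$ be a countable family of subsets of $\Omega$, such that every subset of $\Omega$ of positive measure fills more than half of one of them. Suppose that for each $Q\in\mathcal Q$ there are $c>0$, infinitely many $k$, and $f_k\in\mathcal X_0$ with
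\[
|f_k|\le1,\qquad\|Lf_k\|_2\le k^{15},\qquad\max_{\lambda\le k^{20}}|S_\lambda f_k|\ge c\log k\ \text{ on three quarters of }Q .
\]
Then $L$ diverges maximally on $\Omega$.
\end{lemma}

\begin{proof}
Given $\Phi$ and $\Psi$, let $\mathcal X$ be the closure of $\mathcal X_0$ in the Banach space of continuous functions with finite norm $\|f\|_{\mathcal X}=\|f\|_\infty+\|\Psi(L)^{1/2}f\|_2$. Splitting the spectrum at $k^{20}$, we see that $\|f_k\|_{\mathcal X}\lesssim\Psi(k^{20})^{1/2}$. Therefore
\begin{equation}\label{small}
\Phi(k^{20})\,\|f_k\|_{\mathcal X}=o(\log k).
\end{equation}

Let $\mathcal F_{Q,n}$ be the set of $f\in\mathcal X$ such that $\sup_\lambda|S_\lambda f|/\Phi(\lambda)\le n$ on at least half of $Q$. It is closed, because $f\mapsto S_\lambda f(x)$ is continuous for each $\lambda$ and $x$.

It also has empty interior. Indeed, the partial sums of any $f_0\in\mathcal X_0$ are uniformly bounded, by elliptic regularity. So, for any $t>0$, \eqref{small} shows that $f_0+tf_k/\|f_k\|_{\mathcal X}$ is not in $\mathcal F_{Q,n}$ when $k$ is large.

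By Baire's theorem, some $f\in\mathcal X$ belongs to no $\mathcal F_{Q,n}$. For this function $\sup_\lambda|S_\lambda f|/\Phi(\lambda)=\infty$ almost everywhere in $\Omega$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{domain}]
Choose distinct points $p_0,p_1,\dots$ in a very short arc of the equator, converging to a further point $p_\infty$. Around each $p_i$, $i<\infty$, take a closed disc $D_i$ so small that
\[
\pm p_j\notin D_i\quad\text{and}\quad s_{p_j}\le\delta\ \text{ on }D_i\qquad\text{for all }j\ne i,\ 0\le j\le\infty .
\]
We may assume that all these discs lie well inside a disc of radius $\eta$. Let
\[
\Omega_0=\big\{x\ne\pm p_\infty:\ \operatorname{dist}\big(s_{p_\infty}(x),\{0,\tfrac12,1\}\big)>10\delta\big\},\qquad
\Omega=\{rx:\ 0<r<1,\ x\in\Omega_0\}.
\]
The set $\Omega_0$ misses $U$ and every $D_i$. As $\delta\to0$, its complement shrinks to four great circles. We fix $\delta$ so small that the cone over this complement has volume less than $\eta$ in $\{r<2\}$.

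Call a disc $B$ \emph{admissible} if it belongs to a fixed countable base of discs, $\overline B\subset\Omega_0$, and $s_{p_\infty}$ varies by less than $\delta$ on $\overline B$. Such a disc satisfies the second condition of \eqref{geo} for $p=p_i$ and all large $i$. After discarding some of the points, we can assign an admissible disc $B_i$ to each $p_i$, $i\ge1$, in such a way that every admissible disc occurs infinitely often and \eqref{geo} holds with
\[
p=p_i,\qquad B=B_i,\qquad K=D_0\cup\dots\cup D_{i-1}.
\]

Now we proceed inductively. At step $i$ we apply Proposition~\ref{step} with these data, with $D=D_i$ and with $W_0=\sum_{j<i}\epsilon_jV_j$. The family $V$ is moderate. Taking first $m$ and then $k=k_i>k_{i-1}$ large, we obtain $\epsilon_i$ and $V_i$ such that
\[
\|\epsilon_iV_i\|_{C^{n_0+i}}\le2^{-i-1}\min\big(\eta,\tfrac1{10},\epsilon_1^2,\dots,\epsilon_{i-1}^2\big).
\]
The sum $W=\sum\epsilon_iV_i$ is smooth, has the required size and support, and satisfies \eqref{close} at every step. So \eqref{main} holds in the single domain $\mathcal D_W$ for all $i$.

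Let $\mathcal Q$ be the family of boxes $Q=\{rx:r\in T,\ x\in B\}$, where $B$ is admissible and $T$ is a closed interval in $(0,1)$ with rational endpoints. By the Lebesgue density theorem, it has the property required in Lemma~\ref{baire}.

Fix $Q$, and let $i\to\infty$ with $B_i=B$. By \eqref{rho}, $|\rho|\ge\frac1{100}$ on at least $98\%$ of $T$ for the measure $r^2dr$. Combining this with property iv), with \eqref{main} and with Chebyshev's inequality, we get
\[
\max_{\lambda\le k_i^{20}}|S_\lambda f_{k_i}|\ge c'\log k_i
\]
on three quarters of $Q$. Finally, for large $i$ we have $|f_{k_i}|\le1$ and $\|\Delta f_{k_i}\|_2\le k_i^{15}$, and these functions are supported in the cone over $U$, which misses $\Omega$. Lemma~\ref{baire} completes the proof.
\end{proof}

Multiplying $f$ by $\prod\sin y_a$, we obtain the same phenomenon in the convex domains $\mathcal D_W\times(0,\pi)^{n-3}\subset\R^n$, for every $n\ge4$.

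\section{Divergence on closed manifolds}

Let $ds^2$ be the round metric of $S^2$. The Laplacian of the conformal metric $(1+W)^{-1}ds^2$ is $-(1+W)\Delta$. We treat it together with the Schr\"odinger operator $-\Delta+W$.

\begin{theorem}\label{surface}
Given $\eta>0$ and $n_0\ge2$, there is $W\in C^\infty(S^2)$, supported in a disc of radius $\eta$ and with $\|W\|_{C^{n_0}}<\eta$, such that $-(1+W)\Delta$ diverges maximally on an open set whose complement has area less than $\eta$. The same statement holds for $-\Delta+W$.
\end{theorem}

\begin{proof}
We keep the points, the discs and the set $\Omega_0$ of the last proof. Let $L$ be the operator under consideration, and let $\nu=k(k+1)$. Put $\tau=\epsilon\nu$ in the first case and $\tau=\epsilon$ in the second. Let
\[
R=\sum_{l\ne k}\big(l(l+1)-\nu\big)^{-1}\Pi_l,\qquad\text{so that}\quad(-\Delta-\nu)R=1-\Pi_k .
\]
Fix an open disc $D_0'$ and a smooth function $\theta$ that vanishes near $\overline{D_0'}$ and equals one outside $D_0$. Assuming \eqref{close}, define
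\[
f_k=g,\qquad q_\mu=\theta\big(e_\mu-\tau R(Ve_\mu)\big),\qquad q=\theta Rg .
\]

By property iii), the functions $e_\mu$, $R(Ve_\mu)$ and $Rg$ are negligible on $K$. Both $W_0$ and $1-\theta$ are supported in $K$, so they produce only negligible errors. Hence
\begin{align*}
(L-\nu)q_\mu&=\tau Ve_\mu-\tau(1-\Pi_k)(Ve_\mu)+O(\epsilon^2k^C)=\mu\tau q_\mu+O(\epsilon^2k^C),\\
(L-\nu)q&=g-\Pi_kg+O(\epsilon k^C)=g-\sum_\mu q_\mu+O(\epsilon k^C),
\end{align*}
where the first line uses property ii). Lemma~\ref{spectral} now gives \eqref{main}, with $1$ in place of $b\rho$.

The induction that defines $W$ is unchanged. We finish by applying Lemma~\ref{baire} to $\Omega_0$, with the admissible discs as the family $\mathcal Q$.
\end{proof}

\begin{corollary}
Let $M$ be a closed manifold of dimension $n\ge2$, and let $\eta>0$. There is a $C^\infty$ metric on $M$ whose Laplacian diverges maximally on an open set of volume at least $(1-\eta)\operatorname{vol}(M)$.
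\end{corollary}

\begin{proof}
Let $F$ be a point if $n=2$, and the sphere $S^{n-2}$ otherwise. Take an open disc $D_0''$ with closure in $D_0'$. The set $S^2\setminus D_0''$ is a closed disc, so $(S^2\setminus D_0'')\times F$ embeds in $\R^n$, and hence in $M$.

Give it the product metric, with the conformal metric of Theorem~\ref{surface} on the first factor, and extend this smoothly to $M$. Then multiply by a smooth function with values in $(0,1]$, equal to one on $(S^2\setminus D_0')\times F$ and very small outside the embedded product. With suitable parameters, $\Omega=\Omega_0\times F$ has the required volume.

The functions $g$, $q$ and $q_\mu$ vanish near $\overline{D_0'}$. We may therefore regard them as smooth functions on $M$, constant along $F$ and zero outside the product. The Laplacian of $M$ acts on them as $-(1+W)\Delta$, and this is all that Lemma~\ref{spectral} uses. We conclude with Lemma~\ref{baire}, taking as $\mathcal Q$ the products of admissible discs with balls from a countable base of $F$.
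\end{proof}

In these examples we lose a small set, which contains the support of the perturbation. With a few more dimensions it can be removed.

\begin{corollary}
There is a $C^\infty$ metric on $S^2\times\mathbb T^3$ with the following property. For every nondecreasing $\Phi\ge1$ with $\Phi(\lambda)=o(\log\lambda)$, some continuous function $f$ satisfies $\limsup|S_\lambda f|/\Phi(\lambda)=\infty$ almost everywhere on the whole manifold.
\end{corollary}

\begin{proof}
Choose three rotated copies of the union of the four exceptional great circles that have no common point. For small $\delta$, the corresponding copies $\Omega^1,\Omega^2,\Omega^3$ of $\Omega_0$ cover $S^2$. Theorem~\ref{surface} gives small potentials $W^a$ such that $-\Delta+W^a$ diverges maximally on $\Omega^a$. Let $S^a_\lambda$ be its spectral projections, and $f^a$ the function corresponding to the rate $\Phi(\lambda+1)$.

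Let $G(x)$ be the symmetric $3\times3$ matrix with
\[
G_{aa}=1+W^a,\qquad G_{13}=G_{23}=0,\qquad
G_{12}=\Big((1+W^1)(1+W^2)-\frac3{4(1+W^3)}\Big)^{1/2}.
\]
It is smooth and positive definite, and its determinant is the constant $3/4$. Let $t_1,t_2,t_3$ be the angular coordinates of $\mathbb T^3$. Then the Laplacian of the metric $ds^2+\sum(G^{-1})_{ab}\,dt_a\,dt_b$ is $-\Delta-\sum G_{ab}\,\partial_{t_a}\partial_{t_b}$. For $f=\sum_af^a(x)e^{it_a}$ we get
\[
S_\lambda f(x,t)=\sum_{a=1}^3e^{it_a}S^a_{\lambda-1}f^a(x).
\]
For almost every $x$, the vectors $(c_a)\in\mathbb C^3$ such that $\sum c_aS^a_{\l-1}f^a(x)=O(\Phi(\lambda))$ form a proper subspace. A proper subspace contains $(e^{it_1},e^{it_2},e^{it_3})$ only for a null set of $t$.
\end{proof}

\section{Appendix: Remarks on wave front sets}

We have used the semiclassical wave front set with $h=(k+\frac12)^{-1}$, identifying covectors and vectors by means of the round metric. Let $u$ be a moderate family. A point $(x_0,\xi_0)$ is \emph{not} in $\WF(u)$ if, in local coordinates and for some cutoff $\chi$ with $\chi(x_0)\ne0$,
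\[
\int e^{-ix\cdot\xi/h}\chi(x)u(x)\,dx=O(h^n)\quad\text{for every }n,
\]
uniformly for $\xi$ near $\xi_0$. The set $\WF(u)$ is compact. The following facts are standard; see \cite[Chapters 8, 14 and 15]{Zwo}.

\begin{itemize}
\item[(W1)] The family $u$ is negligible near a compact set $X$ if and only if no point of $\WF(u)$ lies over $X$.

\item[(W2)] If $u$ and $v$ are moderate, so is $uv$, and
\[
\WF(uv)\subset\{(x,\xi+\eta):\ (x,\xi)\in\WF(u),\ (x,\eta)\in\WF(v)\}.
\]
(The Fourier transform of a product is a convolution.) A fixed smooth function has its wave front set in the zero section. If $\chi$ is supported away from $\pm p$, then $\chi e^{\pm i\vartheta/h}$ is moderate, and its wave front set consists of vectors $\pm\nabla\vartheta$ over the support of $\chi$.

\item[(W3)] If $F_h$ stays in a bounded subset of $C_c^\infty(0,\infty)$, then $\WF(F_h(h\Lambda)u)\subset\WF(u)$. If the lengths of the vectors in $\WF(u)$ lie in an open interval $T\subset\R$, then the sum of the $\Pi_lu$ with $h(l+\frac12)\notin T$ is negligible. Conversely, if $u\in\Hk$ then all these lengths equal one. These statements follow from the functional calculus of $-h^2\Delta$.

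\item[(W4)] (Egorov's theorem.) If $\WF(u)$ does not meet the zero section, then $e^{it\Lambda}$ transports it along the geodesic flow with unit speed, uniformly for $|t|\le2\pi$.
\end{itemize}

The uniformity in auxiliary indices follows by applying these facts to an arbitrary choice of index for each $k$. In particular, they pass to sums of $O(k^C)$ terms with coefficients of size $O(k^C)$.

\end{document}
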